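\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[letterpaper, top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\mc}{\mathcal}
\newcommand{\conv}{\mathrm{conv}}

\title{Facing Edges, Turning Sets, and a\\ Quadratic Lower Bound for Empty Pentagons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\thispagestyle{empty}

\begin{abstract}
Let $S$ be a set of $n$ points in general position in the plane. We say that two edges of $S$ face each other if they are opposite sides of a convex quadrilateral and the wedge between their lines contains no point of $S$. The known superlinear polynomial bounds on the number of empty convex pentagons lose a power of $n$ because one edge may face a long convex chain of others. We associate with each edge a turning set, and use these sets to account for all such chains at once.

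As a result, we prove that $S$ has $\Omega(n^2)$ empty convex pentagons. This is the conjectured order of growth, it is best possible, and it improves the $\Omega(n^{20/11})$ bound of Astudillo-Marb\'an and Sol\'e-Pi. More precisely, a positive fraction of all pairs of points of $S$ are sides or diagonals of empty convex pentagons. We deduce that, for an absolute constant $c>0$, the set $S$ has at least $(1+c)n^2-O(n)$ empty triangles and at least $(\frac12+c)n^2-O(n)$ empty convex quadrilaterals. The bound for triangles answers a question of B\'ar\'any and K\'arolyi.
\end{abstract}

\section{Introduction}

Let $S$ be a finite planar point set in general position, that is, with no three points on a line. A convex polygon whose vertices belong to $S$ is called empty if no point of $S$ lies in its interior. Write $g_k(S)$ for the number of empty convex $k$-gons of $S$, and $f_k(n)$ for the least value of $g_k(S)$ over all sets of $n$ points in general position. Erd\H{o}s~\cite{Erdos1978} asked for which $k$ the function $f_k$ is eventually positive. Harborth~\cite{Harborth1978} showed that any ten points span an empty convex pentagon, and Horton~\cite{Horton1983} showed that $f_k$ vanishes identically for $k\geq 7$. The remaining case $k=6$ was decided, with a positive answer, by Nicol\'as~\cite{Nicolas2007} and by Gerken~\cite{Gerken2008}.

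For $3\leq k\leq 6$ one has $f_k(n)=O(n^2)$. The best constants are due to B\'ar\'any and Valtr~\cite{Barany2004}; for instance, $f_5(n)\leq 1.0207n^2+o(n^2)$. In the other direction, $f_3(n)\geq(1-o(1))n^2$ and $f_4(n)\geq(\frac12-o(1))n^2$~\cite{Barany1987}, and later work has improved only the lower-order terms, to $f_3(n)\geq n^2+\Omega(n\log^{2/3}n)$ and $f_4(n)\geq \frac12n^2+\Omega(n\log^{3/4}n)$~\cite{Aichholzer2020}. B\'ar\'any and K\'arolyi~\cite{Barany2001} asked whether $f_3(n)\geq(1+\varepsilon)n^2$ for some fixed $\varepsilon>0$ and all large $n$. Pinchasi, Radoi\v{c}i\'c and Sharir~\cite{Pinchasi2006} proved that a positive answer would imply both a better constant for $f_4$ and the conjectured bound $f_5(n)=\Omega(n^2)$.

The lower bounds for $f_5$ remained linear until Aichholzer et al.~\cite{Aichholzer2020} obtained $\Omega(n\log^{4/5}n)$ with the help of a computer. In 2026, Astudillo-Marb\'an and Sol\'e-Pi~\cite{Astudillo2026} proved $f_5(n)=\Omega(n^{20/11})$, the best bound prior to this paper, and Nicol\'as~\cite{Nicolas2026} independently proved $f_5(n)=\Omega(n^{3/2})$. Both proofs begin by finding a pentagon in each of quadratically many thin wedges with apex in $S$. The same pentagon may be found from many apexes, but then these apexes form a few convex chains, and a long convex chain encloses many pentagons of its own. The difficulty is that different chains overlap, so the pentagons they enclose cannot simply be added up.

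In this paper we prove that $f_5(n)=\Theta(n^2)$. Call two points of $S$ a \emph{chord} if they are vertices of a common empty convex pentagon. Our main result (Theorem~\ref{main_theorem}) states that $S$ has $\Omega(n^2)$ chords. To overcome the overlaps, we charge each chord joining two vertices of a chain to a side of that chain, by a rule which depends on the chord alone and never produces more than two edges. The same rule bounds the number of points enclosed by a typical chain. Counting chords instead of pentagons also allows us to improve the leading constants for $f_3$ and $f_4$, and so to answer the question of B\'ar\'any and K\'arolyi (Corollary~\ref{triangles_corollary}).

The reduction in Section~\ref{visibility_section} follows~\cite{Astudillo2026} and~\cite{Nicolas2026}, and the blocking argument in Section~\ref{convex_section} is that of~\cite{Nicolas2026}. We prove both in the form needed for chords. The new ingredients are the turning sets of Section~\ref{turning_section}, the estimate they give in Theorem~\ref{tail_theorem}, and the comparison of chords with empty triangles in Section~\ref{triangles_section}. The only result that our lower bounds take for granted is Harborth's Theorem: \emph{every set of ten points in general position spans an empty convex pentagon.}

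\section{Visibility Sets and Facing Edges}
\label{visibility_section}

From now on, $S$ is a set of $n\geq 10$ points in general position. A small perturbation does not change the orientation of any triple, and hence does not change the empty convex polygons. We may therefore assume that no line through two points of $S$ is horizontal and that no two such lines are parallel.

Our notation is based on that of~\cite{Nicolas2026}. Let $E$ be the set of the $n(n-1)$ ordered pairs of distinct points of $S$. We call its elements edges. For $e=(p,q)\in E$, let $\mc{L}(e)$ be the line through $p$ and $q$, directed from $p$ to $q$, and let $\mc{H}^+(e)$ and $\mc{H}^-(e)$ be the open half-planes to its left and to its right. The \emph{visibility set} $V(e)$ consists of the points $z\in S\cap\mc{H}^+(e)$ for which the triangle $\conv(p,q,z)$ is empty.

Let $P$ be the set of empty convex pentagons of $S$, and let $D$ be the set of edges $(p,q)$ such that $\{p,q\}$ is a chord. Thus $|D|$ is twice the number of chords, and $|D|\leq 20|P|$.

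We say that two edges $e$ and $e'$ \emph{face} each other if
\begin{itemize}
\item both endpoints of $e'$ lie in $\mc{H}^+(e)$, and both endpoints of $e$ lie in $\mc{H}^+(e')$;
\item $\mc{H}^+(e)\cap\mc{H}^+(e')$ contains no point of $S$.
\end{itemize}
This relation is symmetric. The \emph{degree} $d(e)$ is the number of edges that face $e$. Facing pairs are the configurations counted by the parameter $T_2$ of~\cite{Pinchasi2006}. In the language of~\cite{Nicolas2026}, the edges facing $e$ are the sides of the convex chain formed by the $C$-set of $e$.

\begin{lemma}
Let $V(p,q)=\{z_1,\ldots,z_k\}$, listed so that the angle $\angle qpz_i$ increases with $i$. Then, for $1\leq i<k$, the points $p,q,z_i,z_{i+1}$ are the vertices, in counterclockwise order, of an empty convex quadrilateral.
\label{quadrilateral_lemma}
\end{lemma}

\begin{proof}
We have $\angle pqz_{i+1}<\angle pqz_i$, for otherwise $z_i$ would lie inside $\conv(p,q,z_{i+1})$. Hence the segments $pz_i$ and $qz_{i+1}$ cross, and the four points form a convex quadrilateral in the stated order. Suppose it is not empty, and let $x$ be the point of $S$ in its interior that is nearest to $\mc{L}(p,q)$. Then $x\in V(p,q)$. Since $x$ is inside the quadrilateral but outside the empty triangle $\conv(p,q,z_i)$, we get $\angle qpz_i<\angle qpx<\angle qpz_{i+1}$. This contradicts the choice of the listing.
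\end{proof}

The next theorem is a variant of~\cite[Theorem~1]{Nicolas2026}.

\begin{theorem}
Let $e=(p,q)\in E$. For all but at most $d(e)+1$ points $z\in V(e)$, some pentagon in $P$ has $p$, $q$ and $z$ among its vertices.
\label{visibility_theorem}
\end{theorem}

\begin{proof}
List $V(e)$ as in Lemma~\ref{quadrilateral_lemma}, and put $e_i=(z_i,z_{i+1})$ for $1\leq i<k$. At most $d(e)$ of the edges $e_i$ face $e$. It is therefore enough to show that if $e_i$ does not face $e$, then the quadrilateral $Q=\conv(p,q,z_i,z_{i+1})$ extends to an empty convex pentagon.

By Lemma~\ref{quadrilateral_lemma}, each of $e$ and $e_i$ has its endpoints to the left of the other. So if they do not face each other, the region $W=\mc{H}^+(e)\cap\mc{H}^+(e_i)$ contains a point of $S$. As $Q$ is empty, this point lies in $\mc{H}^-(q,z_i)$ or in $\mc{H}^-(z_{i+1},p)$. The two cases are symmetric, and we consider the first. Let $x$ be the point of $S\cap W\cap\mc{H}^-(q,z_i)$ nearest to $\mc{L}(q,z_i)$. The interior of $\conv(q,x,z_i)$ is contained in $W\cap\mc{H}^-(q,z_i)$, so this triangle is empty. Its union with $Q$ is an empty pentagon. This pentagon is convex at $q$ because $x\in\mc{H}^+(e)$, and it is convex at $z_i$ because $x\in\mc{H}^+(e_i)$. Hence it belongs to $P$.
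\end{proof}

It is convenient to describe the angular order about a point $t\in S$ in different coordinates. Take $t$ as the origin and apply the projective map $(x,y)\mapsto(-x/y,-1/y)$ to the open half-plane below $t$. This map preserves segments, and hence convexity. It takes rays from $t$ to vertical rays, and it takes a triangle $\conv(t,p,q)$, with $t$ removed, to the vertical half-strip above the segment $pq$. We call the image of the points of $S$ below $t$ the \emph{lower view} from $t$, and we use the same names for the points and their images. The \emph{upper view} is defined in the same way after rotating the plane by $\pi$. A \emph{block} at $t$ is a set of ten points that are consecutive, from left to right, in one of the two views from $t$.

The following lemma and its proof are due to Astudillo-Marb\'an and Sol\'e-Pi~\cite[Lemma~2.2]{Astudillo2026}. A version with nine points in place of ten is given in~\cite[Theorem~3]{Nicolas2026}.

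\begin{lemma}
Let $X$ be a block at $t$. Then either $(t,x)\in D$ for some $x\in X$, or $t\in V(p,q)$ for some $(p,q)\in D$ with $p,q\in X$.
\label{block_lemma}
\end{lemma}

\begin{proof}
Suppose that neither alternative holds, and let $x_1,\ldots,x_{10}$ be the points of $X$ from left to right. The convex hull of $t$ and any run of consecutive points of a view contains no other point of $S$. So, by Harborth's Theorem, some pentagon of $P$ has its vertices in $\{t,x_1,\ldots,x_9\}$. By assumption $t$ is not one of its vertices. Neither are two consecutive points $x_i$ and $x_{i+1}$, because $\conv(t,x_i,x_{i+1})$ is empty. Its vertices are therefore $x_1,x_3,x_5,x_7,x_9$. In the same way, $x_2,x_4,x_6,x_8,x_{10}$ are the vertices of a pentagon of $P$.

It follows that, for $2\leq i\leq 9$, the pair $\{x_{i-1},x_{i+1}\}$ is a chord, and so the triangle $\conv(t,x_{i-1},x_{i+1})$ is not empty. In the view, this means that $x_i$ lies above the segment $x_{i-1}x_{i+1}$. Thus $x_1,\ldots,x_{10}$ is a concave chain, and $\conv(x_1,\ldots,x_5)\in P$. Now $\{x_1,x_2\}$ is a chord and $\conv(t,x_1,x_2)$ is empty, which is a contradiction.
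\end{proof}

Summing over the blocks gives the analogue of~\cite[Theorem~4]{Nicolas2026} for chords.

\begin{theorem}
$\displaystyle 2|D|+\sum_{e\in D}d(e)\geq\tfrac{1}{10}n(n-19)$.
\label{blocks_theorem}
\end{theorem}

\begin{proof}
For each $t\in S$, cut each of the two views from $t$ into disjoint blocks, leaving at most nine points over in each view. This produces at least $\frac{1}{10}n(n-19)$ pairs $(t,X)$, where $X$ is one of the chosen blocks at $t$. Note that $X$ is determined by $t$ and any one point of $X$.

Consequently, at most $|D|$ of the pairs $(t,X)$ satisfy the first alternative of Lemma~\ref{block_lemma}. For each of the other pairs, choose $e\in D$ with both endpoints in $X$ and with $t\in V(e)$. Different pairs $(t,X)$ give different pairs $(t,e)$. Moreover, no pentagon of $P$ has $t$ and an endpoint of $e$ as vertices, since the first alternative fails. By Theorem~\ref{visibility_theorem}, each $e$ is chosen at most $d(e)+1$ times. So the total number of pairs is at most $|D|+\sum_{e\in D}(d(e)+1)$.
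\end{proof}

\section{Turning Sets}
\label{turning_section}

If the degrees were bounded, Theorem~\ref{blocks_theorem} would already give $|D|=\Omega(n^2)$. We now introduce the tool that deals with edges of large degree.

Let $e\in E$, let $y$ be either endpoint of $e$, and let $y'$ be the other endpoint. We say that an edge $(x,y)$ \emph{turns into} $e$ if $x\in\mc{H}^-(e)$ and the open cone
\[
\{\,y+\alpha(y-x)+\beta(y'-y):\ \alpha>0,\ \beta>0\,\}
\]
contains no point of $S$. In words, if we extend the segment $xy$ beyond $y$ and rotate the extension about $y$ toward $y'$, then $y'$ is the first point that we meet, as in a step of the gift-wrapping algorithm for convex hulls. The \emph{turning set} $T(e)$ is the set of all edges that turn into $e$, at either of its endpoints.

\begin{lemma}
Every edge belongs to at most two turning sets. In particular,
\[
\sum_{e\in E}|T(e)|\leq 2n^2
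\qquad\mbox{and}\qquad
\sum_{e\in E}|T(e)\cap D|\leq 2|D|.
\]
\label{sum_lemma}
\end{lemma}

\begin{proof}
Suppose $(x,y)\in T(e)$, and let $\rho$ be the ray from $y$ in the direction $y-x$. By general position, $\rho$ contains no point of $S-\{y\}$. Since $x\in\mc{H}^-(e)$, the ray $\rho$ leads into $\mc{H}^+(e)$. If $e=(y,y')$, it follows that $y'$ is the first point of $S-\{y\}$ met when $\rho$ rotates clockwise about $y$. If $e=(y',y)$, then $y'$ is the first point met when $\rho$ rotates counterclockwise. In each case $e$ is determined by $(x,y)$.
\end{proof}

Suppose that $e'$ faces $e$. The \emph{foot} of $e'$ with respect to $e$ is the endpoint of $e'$ that is nearer to $\mc{L}(e)$. Although $T(e')$ was defined without reference to $e$, it records every point that lies between $\mc{L}(e)$ and the parallel line through the foot.

\begin{lemma}
Suppose that $e'$ faces $e$, and let $y$ be the foot of $e'$ with respect to $e$. If $x\in S\cap\mc{H}^+(e)$ is nearer to $\mc{L}(e)$ than $y$ is, then $(x,y)\in T(e')$.
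\label{foot_lemma}
\end{lemma}

\begin{proof}
Let $y'$ be the other endpoint of $e'$. The point $x$ is not an endpoint of $e'$, and it is not in $\mc{H}^+(e')$ because $e'$ faces $e$. Hence $x\in\mc{H}^-(e')$.

Consider the open cone with apex $y$ spanned by $y-x$ and $y'-y$. Moving from $y$ along either of these vectors increases the distance from $\mc{L}(e)$, so the cone is contained in $\mc{H}^+(e)$. The first vector leads into $\mc{H}^+(e')$ and the second runs along $\mc{L}(e')$, so the cone is also contained in $\mc{H}^+(e')$. Since $e'$ faces $e$, the cone contains no point of $S$.
\end{proof}

Thus, many edges that face a common edge and have small turning sets give a large convex polygon with few interior points. If their turning sets also meet $D$ in few edges, then few pairs of vertices of this polygon are chords.

\begin{theorem}
Let $e\in E$ and let $F$ be a nonempty set of edges that face $e$. Suppose that $|T(e')|\leq N$ and $|T(e')\cap D|\leq N'$ for all $e'\in F$. Then there exists a set $B\subseteq S$ in convex position such that:
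\begin{itemize}
\item $|B|\geq|F|-1$.
\item At most $N$ points of $S$ lie in the interior of $\conv(B)$.
\item At most $N'|B|$ chords have both of their points in $B$.
\end{itemize}
\label{feet_theorem}
\end{theorem}

\begin{proof}
Let $B$ be the set of feet, with respect to $e$, of the edges in $F$. Put $U=S\cap\mc{H}^+(e)$. Each $e'\in F$ has its endpoints in $U$ and all other points of $U$ to its right, so it is a side of $\conv(U)$. Hence $B$ consists of vertices of $\conv(U)$ and is in convex position. Each side occurs in $F$ with at most one orientation. Two different sides can have the same foot only if that foot is the vertex of $\conv(U)$ nearest to $\mc{L}(e)$. Therefore $|B|\geq|F|-1$.

For each $y\in B$, choose an edge $e_y\in F$ with foot $y$. Let $y^*$ be the point of $B$ farthest from $\mc{L}(e)$. If $x\in S$ is interior to $\conv(B)$, then $x$ lies in $\mc{H}^+(e)$ and is nearer to $\mc{L}(e)$ than $y^*$ is. By Lemma~\ref{foot_lemma}, $(x,y^*)\in T(e_{y^*})$. So there are at most $N$ such points.

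Finally, let $\{x,y\}\subseteq B$ be a chord, with $x$ nearer to $\mc{L}(e)$ than $y$. By Lemma~\ref{foot_lemma} again, $(x,y)\in T(e_y)\cap D$. Each $y\in B$ therefore accounts for at most $N'$ such chords.
\end{proof}

\section{Chords in Convex Subsets}
\label{convex_section}

We next show that a polygon of the kind produced by Theorem~\ref{feet_theorem} must have many chords among its vertices. The argument is that of~\cite[Theorem~12]{Nicolas2026}, where the conclusion is stated for pentagons. Weighting a diagonal by the reciprocal of its length is also the method used in~\cite{Dumitrescu2009} for blocking the segments spanned by a set in convex position.

\begin{theorem}
Let $\lambda\geq 0$, and let $B\subseteq S$ be a set of $m\geq\exp(2\lambda+4)$ points in convex position. Suppose that at most $\lambda m$ points of $S$ lie in the interior of $\conv(B)$. Then at least $\exp(-2\lambda-3)\,m^2$ chords have both of their points in $B$.
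\label{convex_theorem}
\end{theorem}

\begin{proof}
Let $y_1,\ldots,y_m$ be the points of $B$ in clockwise order. Put $\theta=\exp(-2\lambda-2)$ and $k=\lfloor\theta(m-1)\rfloor$. Since $\theta m\geq\exp(2)>7$, we have $k>\theta m-2>\frac57\theta m$. In particular,
\[
3\leq k\leq m-2\qquad\mbox{and}\qquad k\geq\exp(-2\lambda-3)\,m.
\]
We consider the pairs of indices $(i,j)$ with $1\leq i<j\leq m$ and $k\leq j-i\leq m-2$. Such a pair has length $j-i$ and weight $1/(j-i)$. The total weight of these pairs is
\begin{equation}
\sum_{\ell=k}^{m-2}\frac{m-\ell}{\ell}\ \geq\ m\ln\frac{m-1}{k}-m\ \geq\ (2\lambda+1)m.
\label{total_weight}
\end{equation}

For $i<j$, let $R_{ij}=\conv(y_i,y_{i+1},\ldots,y_j)$. When $i<h<j$, the triangle $\conv(y_i,y_h,y_j)$ contains a point of $V(y_i,y_j)$, namely its point of $S-\{y_i,y_j\}$ nearest to $\mc{L}(y_i,y_j)$. Hence $V(y_i,y_j)\cap R_{ij}$ is nonempty for each of our pairs. If this set consists of a single point $z$, we say that $z$ \emph{blocks} $(i,j)$. In that case $z$ belongs to all the triangles $\conv(y_i,y_h,y_j)$ with $i<h<j$. There are at least two of these triangles, so $z\notin B$, and by general position $z$ is interior to each of them.

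First we show that if $(i,j)$ is not blocked, then $\{y_i,y_j\}$ is a chord. Applying Lemma~\ref{quadrilateral_lemma} to the point set $S\cap R_{ij}$, we obtain an empty convex quadrilateral in $R_{ij}$ with side $y_iy_j$. Since $j-i\leq m-2$, the set $S\cap\conv(B)\cap\mc{H}^-(y_i,y_j)$ is nonempty, and its point nearest to $\mc{L}(y_i,y_j)$ forms an empty triangle with $y_i$ and $y_j$. The union of the quadrilateral and the triangle is an empty pentagon contained in $\conv(B)$. Its angles at $y_i$ and $y_j$ are less than $\pi$, because these points are vertices of $\conv(B)$. So the pentagon is convex.

Now we bound the weight of the pairs blocked by one point $z$. Let $(i,j)$ and $(i',j')$ be two different such pairs. We make two observations.
\begin{enumerate}
\item It is impossible that $j\leq i'$. Indeed, $R_{ij}$ and $R_{i'j'}$ would then have disjoint interiors, whereas $z$ is interior to both.
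\item It is impossible that $i\leq i'<j'\leq j$. Indeed, one of $i'$ and $j'$, call it $h$, would then lie strictly between $i$ and $j$, and $R_{i'j'}$ would be contained in $R_{ih}$ or in $R_{hj}$. The triangle $\conv(y_i,y_h,y_j)$ and the polygon $R_{i'j'}$ would have disjoint interiors, whereas $z$ is interior to both.
\end{enumerate}
Let $(i,j)$ be a shortest pair blocked by $z$, and let $\ell=j-i$. By the two observations, every other pair blocked by $z$ has an entry strictly between $i$ and $j$. By the second observation, no two pairs blocked by $z$ have the same first entry or the same second entry. Thus $z$ blocks at most $2(\ell-1)+1$ pairs, each of weight at most $1/\ell$. Their total weight is less than $2$.

The blocked pairs therefore have total weight at most $2\lambda m$. By~\eqref{total_weight}, the other pairs have total weight at least $m$. Each has weight at most $1/k$, so there are at least $km\geq\exp(-2\lambda-3)\,m^2$ of them.
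\end{proof}

\section{The $\Omega(n^2)$ Lower Bound for Pentagons}

We can now compare Theorems~\ref{feet_theorem} and~\ref{convex_theorem}. They show that if $e$ has large degree, then for most edges $e'$ facing $e$, either $T(e')$ or $T(e')\cap D$ is large compared with $d(e)$. To make use of this, we count each facing pair from its member of larger degree. The turning set in question is then large compared with $d(e')$ as well, and Lemma~\ref{sum_lemma} applies.

\begin{theorem}
Let $\Lambda\geq1$ and $K=\exp(10\Lambda+6)$. Then
\[
\sum_{e\in E:\ d(e)\geq K}d(e)\ \leq\ \frac{8n^2}{\Lambda}+8K|D|.
\]
\label{tail_theorem}
\end{theorem}

\begin{proof}
Denote the sum by $Z$. It is the number of ordered pairs $(e,e')$ of facing edges with $d(e)\geq K$. Let $I$ be the set of those pairs that also satisfy $d(e')\leq d(e)$. If a pair $(e,e')$ counted by $Z$ is not in $I$, then $d(e')>d(e)\geq K$, and so $(e',e)\in I$. Hence $Z\leq2|I|$. Define
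\begin{align*}
I_1&=\{(e,e')\in I:\ |T(e')|>\Lambda\, d(e')\},\\
I_2&=\{(e,e')\in I:\ |T(e')\cap D|>d(e')/K\},
\end{align*}
and let $I_3=I-(I_1\cup I_2)$. An edge $e'$ is the second entry of at most $d(e')$ pairs in $I$. Therefore, by Lemma~\ref{sum_lemma},
\[
|I_1|\leq\frac1\Lambda\sum_{e'\in E}|T(e')|\leq\frac{2n^2}{\Lambda}
\qquad\mbox{and}\qquad
|I_2|\leq K\sum_{e'\in E}|T(e')\cap D|\leq2K|D|.
\]

To bound $|I_3|$, fix an edge $e$ of degree $d=d(e)\geq K$, and let $F=\{e':(e,e')\in I_3\}$. We claim that $|F|\leq d/4$. Suppose not. Every $e'\in F$ has $d(e')\leq d$, and so it satisfies $|T(e')|\leq\Lambda d$ and $|T(e')\cap D|\leq d/K$. Let $B$ be the set given by Theorem~\ref{feet_theorem} for $N=\Lambda d$ and $N'=d/K$, and let $m=|B|$. Then
\[
m>\frac d4-1\geq\frac d5\geq\frac K5>\exp(10\Lambda+4),
\]
and the interior of $\conv(B)$ contains at most $\Lambda d\leq5\Lambda m$ points of $S$. By Theorem~\ref{convex_theorem} with $\lambda=5\Lambda$, at least $\exp(-10\Lambda-3)\,m^2$ chords have both points in $B$. On the other hand, by Theorem~\ref{feet_theorem}, the number of these chords is at most
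\[
\frac{dm}{K}\leq\frac{5m^2}{K}<\exp(-10\Lambda-3)\,m^2.
\]
This contradiction proves the claim. Summing over $e$ gives $|I_3|\leq Z/4$.

Altogether, $Z\leq2|I|\leq 4n^2/\Lambda+4K|D|+Z/2$, and the theorem follows.
\end{proof}

\begin{theorem}
Let $c=2^{-1500}$. For every set $S$ of $n\geq10$ points in general position,
\[
|D|\geq26\,cn^2\qquad\mbox{and}\qquad|P|\geq cn^2.
\]
In particular, $f_5(n)=\Theta(n^2)$.
\label{main_theorem}
\end{theorem}

\begin{proof}
If $n<190$, the first inequality holds because $|D|\geq20$ by Harborth's Theorem. Suppose $n\geq190$. Let $\Lambda=100$ and $K=\exp(1006)$. The edges of $D$ whose degree is less than $K$ contribute at most $K|D|$ to $\sum_{e\in D}d(e)$, and Theorem~\ref{tail_theorem} bounds the contribution of the others. Hence, by Theorem~\ref{blocks_theorem},
\[
\tfrac1{10}n(n-19)\ \leq\ 2|D|+\sum_{e\in D}d(e)\ \leq\ (9K+2)|D|+\tfrac{8}{100}n^2.
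\]
It follows that
\[
10K|D|\ \geq\ \tfrac1{50}n^2-\tfrac{19}{10}n\ \geq\ \tfrac1{100}n^2.
\]
Since $K<2^{1452}$, we obtain $|D|\geq n^2/(1000K)\geq26\,cn^2$.

The second inequality follows from $|D|\leq20|P|$. The matching upper bound on $f_5(n)$ is the one from~\cite{Barany2004} quoted in the introduction.
\end{proof}

\section{Empty Triangles and Quadrilaterals}
\label{triangles_section}

A quadratic number of empty pentagons does not immediately give a quadratic number of additional empty triangles, since many pentagons can share a triangle. We show that a quadratic number of chords does. The first part of the proof recovers, as an inequality, Garc\'ia's formula for the number of empty triangles~\cite{Garcia2012}. The second part bounds the number of chords by the excess term in that formula.

\begin{theorem}
We have
\[
g_3(S)\geq n^2-5n+7+\tfrac1{26}|D|
\qquad\mbox{and}\qquad
g_4(S)\geq\tfrac12n^2-\tfrac72n+6+\tfrac1{26}|D|.
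\]
\label{triangles_theorem}
\end{theorem}

\begin{proof}
Let $t$ be a point of $S$ other than the lowest one, and let $x_1,\ldots,x_k$ be the points of the lower view from $t$, from left to right. For $i<j$, let $s(i,j)$ be the slope of the segment $x_ix_j$ in the view. Call the pair $(i,j)$ \emph{open} if no point of the view lies directly above this segment. The open pairs correspond to the empty triangles whose highest vertex is $t$.

For $i<k$, let $r(i)$ be the index $j>i$ that maximizes $s(i,j)$. For $j>1$, let $l(j)$ be the index $i<j$ that minimizes $s(i,j)$. The pairs $(i,r(i))$ and $(l(j),j)$ are open, and we call them \emph{tangent} pairs. Let $M_t$ be the set of open pairs that are not tangent. A pair is tangent in both ways exactly when it is a side of the upper hull of the view. If there are $u_t$ such sides, the number of open pairs is $2(k-1)-u_t+|M_t|$.

The $u_t$ triangles corresponding to these sides have pairwise disjoint interiors, and their interiors miss the convex hull of the points below $t$. So, as $t$ varies, we obtain empty triangles with pairwise disjoint interiors. They are faces of a triangulation of $S$, and hence $\sum_t u_t\leq2n-5$. Since $k$ takes each of the values $1,\ldots,n-1$ once,
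\begin{equation}
g_3(S)\ \geq\ (n-1)(n-2)-(2n-5)+\sum_t|M_t|\ =\ n^2-5n+7+\sum_t|M_t|.
\label{excess}
\end{equation}

We now count the chords of the pentagons whose highest vertex is $t$. Let $A_t$ be the union of the sets $\{l(i),i,j,r(j)\}$ over all $(i,j)\in M_t$, with undefined values omitted. Then $|A_t|\leq4|M_t|$. Consider a pentagon of $P$ with highest vertex $t$, and let its other vertices be $x_a,x_i,x_j,x_b$, where $a<i<j<b$. All six pairs of these indices are open. In the view the four points form a convex chain, so
\[
s(a,i)<s(a,j)<s(i,j)<s(i,b)<s(j,b).
\]
The second and third inequalities show that $i\neq l(j)$ and $j\neq r(i)$, so $(i,j)\in M_t$. The first shows that $i\neq r(a)$, so either $(a,i)\in M_t$ or $a=l(i)$. The last shows that $j\neq l(b)$, so either $(j,b)\in M_t$ or $b=r(j)$. In every case, $\{a,i,j,b\}\subseteq A_t$.

Consequently, at most $|A_t|$ of the chords of these pentagons contain $t$. The others correspond to open pairs with both entries in $A_t$. At most $2|A_t|$ such pairs are tangent, and at most $|M_t|$ are not. The total is at most $3|A_t|+|M_t|\leq13|M_t|$. Summing over $t$ gives $\frac12|D|\leq13\sum_t|M_t|$. Together with~\eqref{excess}, this proves the bound for triangles.

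Finally, let $(i,j)$ be an open pair with $j\geq i+2$. Among the points $x_h$ with $i<h<j$, choose one at the least vertical distance below the segment $x_ix_j$. Then $t,x_i,x_h,x_j$ are the vertices of an empty convex quadrilateral, in which $t$ is the highest vertex and is adjacent to $x_i$ and $x_j$. Different choices of $t$ and $(i,j)$ thus give different quadrilaterals. The number of pairs with $j=i+1$, summed over all $t$, is $\binom{n-1}{2}$. Hence $g_4(S)\geq g_3(S)-\binom{n-1}{2}$, which proves the bound for quadrilaterals.
\end{proof}

\begin{corollary}
Let $c=2^{-1500}$. For all $n\geq10$,
\[
f_3(n)\geq(1+c)n^2-5n+7
\qquad\mbox{and}\qquad
f_4(n)\geq\left(\tfrac12+c\right)n^2-\tfrac72n+6.
\]
\label{triangles_corollary}
\end{corollary}

\begin{proof}
Combine Theorems~\ref{main_theorem} and~\ref{triangles_theorem}.
\end{proof}

We have not tried to optimize $c$. Its size is due almost entirely to the exponential dependence on $\lambda$ in Theorem~\ref{convex_theorem}, and a polynomial dependence there would give a far larger constant. Of the functions $f_k$, only $f_6$ now has an unknown order of growth. Our argument does not apply to it as it stands, since it would require analogues of Theorems~\ref{visibility_theorem} and~\ref{convex_theorem} for hexagons.

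\begin{thebibliography}{99}

\bibitem{Aichholzer2020}
O.~Aichholzer, M.~Balko, T.~Hackl, J.~Kyn\v{c}l, I.~Parada, M.~Scheucher, P.~Valtr, and B.~Vogtenhuber.
A superlinear lower bound on the number of 5-holes.
\emph{J. Combin. Theory Ser. A} 173 (2020), 105236.

\bibitem{Astudillo2026}
O.~Astudillo-Marb\'an and O.~Sol\'e-Pi.
There are many 5-holes.
arXiv:2603.18484, 2026.

\bibitem{Barany1987}
I.~B\'ar\'any and Z.~F\"uredi.
Empty simplices in Euclidean space.
\emph{Canad. Math. Bull.} 30 (1987), 436--445.

\bibitem{Barany2001}
I.~B\'ar\'any and Gy.~K\'arolyi.
Problems and results around the Erd\H{o}s--Szekeres convex polygon theorem.
In \emph{Discrete and Computational Geometry (JCDCG 2000)}, Lecture Notes in Comput. Sci. 2098, Springer, 2001, 91--105.

\bibitem{Barany2004}
I.~B\'ar\'any and P.~Valtr.
Planar point sets with a small number of empty convex polygons.
\emph{Studia Sci. Math. Hungar.} 41 (2004), 243--266.

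\bibitem{Dumitrescu2009}
A.~Dumitrescu, J.~Pach, and G.~T\'oth.
A note on blocking visibility between points.
\emph{Geombinatorics} 19 (2009), 67--73.

\bibitem{Erdos1978}
P.~Erd\H{o}s.
Some more problems on elementary geometry.
\emph{Austral. Math. Soc. Gaz.} 5 (1978), 52--54.

\bibitem{Garcia2012}
A.~Garc\'ia.
A note on the number of empty triangles.
In \emph{Computational Geometry}, Lecture Notes in Comput. Sci. 7579, Springer, 2012, 249--257.

\bibitem{Gerken2008}
T.~Gerken.
Empty convex hexagons in planar point sets.
\emph{Discrete Comput. Geom.} 39 (2008), 239--272.

\bibitem{Harborth1978}
H.~Harborth.
Konvexe F\"unfecke in ebenen Punktmengen.
\emph{Elem. Math.} 33 (1978), 116--118.

\bibitem{Horton1983}
J.~D. Horton.
Sets with no empty convex 7-gons.
\emph{Canad. Math. Bull.} 26 (1983), 482--484.

\bibitem{Nicolas2007}
C.~M. Nicol\'as.
The empty hexagon theorem.
\emph{Discrete Comput. Geom.} 38 (2007), 389--397.

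\bibitem{Nicolas2026}
C.~M. Nicol\'as.
Visibility sets, empty pentagons, and sufficient conditions for hexagons.
arXiv:2610.23553, 2026.

\bibitem{Pinchasi2006}
R.~Pinchasi, R.~Radoi\v{c}i\'c, and M.~Sharir.
On empty convex polygons in a planar point set.
\emph{J. Combin. Theory Ser. A} 113 (2006), 385--419.

\end{thebibliography}

\end{document}
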